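\documentclass[10pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amsthm,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{question*}{Question}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{parn}{}[subsection]

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_{m}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\wt}{wt}

\begin{document}

\title[Cancellation for bundles of affine planes over curves]{Cancellation for bundles of affine planes over curves and moduli of $\Gm$-actions on $\A^{4}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Bundles of affine planes, cancellation, linearization, Nagata automorphism}
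\subjclass[2020]{14R10, 14R20, 14R25, 14L30}

\begin{abstract}
We prove that, in characteristic zero, bundles of affine planes over a smooth curve satisfy cancellation of line bundles exactly when the curve is affine. Every smooth projective curve carries families, with arbitrarily many parameters, of pairwise non-isomorphic $\A^{2}$-bundles which are not vector bundles, but whose fiber products with a fixed line bundle are all isomorphic to one vector bundle. The construction also gives algebraic families of arbitrarily large dimension of pairwise non-conjugate, stably linearizable $\Gm$-actions on $\A^{4}$. It rests on graded algebras which are polynomial rings only by means of non-homogeneous variables.
\end{abstract}

\maketitle

\section*{Introduction}

A theorem of Sathaye \cite{Sat} says that a flat affine family of affine planes over a discrete valuation ring containing $\mathbb{Q}$ is trivial. Together with the theorem of Bass, Connell and Wright \cite{BCW} that locally polynomial algebras are symmetric algebras, it shows that every such family over a smooth affine curve $C$ in characteristic zero is a vector bundle. Now the affine plane is cancellative over every field of characteristic zero \cite{Fuj,MS,Kam}. It follows that a $C$-scheme $V$ is a vector bundle of rank two as soon as its fiber product with some line bundle is a vector bundle of rank three. This property does not survive in higher rank. The recent counterexample to the Cancellation Problem \cite{OAI} and its generalizations by Asok, Dubouloz, Wendt and Wittich \cite[Theorem B]{ADWW} provide non-trivial $\A^{3}$-fibrations over $\A^{1}$ whose cylinders are trivial.

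Over a projective curve, a bundle of affine spaces need not be a vector bundle even when it has a section, as Iarrobino \cite{Iar} observed. Being a factor of a vector bundle is a much stronger condition, and so the case of rank two calls for a separate answer:

\begin{question*}
Let $C$ be a smooth curve, let $V$ be a scheme over $C$, and suppose that $V\times_{C}L$ is a vector bundle of rank three for some line bundle $L\rightarrow C$. Is $V$ a vector bundle?
\end{question*}

We work over an algebraically closed field $k$ of characteristic zero. The answer depends only on whether $C$ is complete:

\begin{thm*}
The answer is positive for all $V$ if and only if $C$ is affine. If $C$ is projective then, for every $N\geq1$, there exist vector bundles $E$ and $L$ on $C$ of ranks two and one, and Zariski locally trivial $\A^{2}$-bundles $V_{\lambda}\rightarrow C$, $\lambda\in k^{N}$, such that
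\[
V_{\lambda}\times_{C}L\simeq E\oplus L
\]
over $C$. No $V_{\lambda}$ is isomorphic over $C$ to a vector bundle, and no two of them are isomorphic over $C$.
\end{thm*}

For $C=\PP^{1}$, our bundles have the further property that they become trivial when pulled back to $\A^{2}\setminus\{0\}$. They can therefore be viewed as actions of the multiplicative group on $\A^{4}$, and this relates them to the Linearization Problem. Schwarz \cite{Sch} obtained continuous families of inequivalent actions of $\mathrm{O}_{2}(\mathbb{C})$ on $\mathbb{C}^{4}$ from equivariant vector bundles, a method which yields nothing for commutative groups \cite{MMP}. All actions of $\mathbb{C}^{*}$ on $\mathbb{C}^{n}$, $n\leq3$, are linearizable, see \cite{KKMLR}. Asanuma found non-linearizable $\Gm$-actions on $\A^{4}$ in positive characteristic \cite{As94} and on the real affine $5$-space \cite{As99}. Over $\mathbb{C}$, the varieties of \cite{OAI,ADWW} give non-linearizable actions, with arbitrarily many parameters, from dimension five on; these are recognized by their fixed loci. Our construction gives moduli in the smallest possible dimension, and neither the fixed locus nor the stable conjugacy class detects them:

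\begin{cor*}
For every $N\geq1$ there is an algebraic family, parametrized by $\A^{N}$, of pairwise non-conjugate and non-linearizable $\Gm$-actions on $\A^{4}$. Each of them has a unique fixed point, and their products with a suitable one-dimensional representation are all conjugate to the same linear action on $\A^{5}$.
\end{cor*}

The examples are built from the Nagata automorphism \cite{Nag}, which also underlies the $\A^{2}$-bundles attached to the V\'en\'ereau polynomials in \cite{KZ,BP}. It presents a graded polynomial ring $k[a,b][x,y]$ as a modification of another one, $k[a,b][f,g]$, along the divisor $a=0$. We move the center of this modification by a homogeneous, area preserving automorphism of an infinitesimal neighborhood of the divisor. By a result of van den Essen, Maubach and V\'en\'ereau \cite{EMV} this automorphism lifts to a polynomial one, so the new algebra is again a polynomial ring. The lift is not homogeneous, however, and the main point is that no homogeneous variables exist at all. Such a variable would define a line in the generic fiber with a definite proportion of its branches very close to the displaced center, and the Abhyankar--Moh Theorem forbids this. The line bundle $L$ that we obtain has negative degree. We do not know whether there are examples with $L$ trivial, and our results do not decide the Cancellation Problem for $\A^{3}$.

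Section one collects the facts on graded algebras, automorphisms and lines that we need. In section two we construct the graded algebras and distinguish them from each other. The third section draws the consequences for bundles over curves and for $\Gm$-actions.

\section{Background on bundles of affine planes}

Gradings are by $\mathbb{Z}$. The degree of a homogeneous element $h$ is called its \emph{weight} and is denoted by $\wt h$; the word degree is kept for polynomials. We put $R=k[a,b]$, with $\wt a=\wt b=1$, and $\PP^{1}=\mathrm{Proj}(R)$.

\subsection{Graded algebras and bundles over curves}

\begin{parn}\label{par:VA}
A graded $R$-algebra $A$ determines a scheme $V(A)\rightarrow\PP^{1}$, obtained by gluing the spectra of the weight zero parts of $A[a^{-1}]$ and $A[b^{-1}]$. These two rings are isomorphic to $A/(a-1)$ and $A/(b-1)$. So if $A$ is a polynomial ring over $R$ in two variables, homogeneous or not, then $V(A)$ is a Zariski locally trivial $\A^{2}$-bundle. If $t$ is a new variable of weight $d$, then $V(A[t])$ is the fiber product of $V(A)$ with the total space of $\OO_{\PP^{1}}(d)$.
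\end{parn}

\begin{parn}\label{par:S}
Let $C$ be a smooth connected projective curve and let $\gamma:C\rightarrow\PP^{1}$ be a finite morphism. The graded ring $S=\bigoplus_{j\geq0}H^{0}(C,\gamma^{*}\OO_{\PP^{1}}(j))$ is a normal domain, finite and free over $R$, with $S_{0}=k$. We denote its field of fractions by $K$. The complement of the vertex in $\Spec(S)$ is the $\Gm$-torsor over $C$ deduced from $\A^{2}\setminus\{0\}\rightarrow\PP^{1}$ by base change.

Suppose that $A$ is a graded $R$-algebra which is a polynomial ring over $R$. The pull-back of $\gamma^{*}V(A)$ to this torsor is the complement of a closed subset of codimension two in the normal variety $\Spec(S\otimes_{R}A)$, so its ring of functions is $S\otimes_{R}A$. Hence, for two such algebras $A$ and $A'$, an isomorphism $\gamma^{*}V(A)\simeq\gamma^{*}V(A')$ over $C$ induces an isomorphism of graded $S$-algebras $S\otimes_{R}A\simeq S\otimes_{R}A'$.
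\end{parn}

\begin{parn}\label{par:val}
The height one primes of $S$ containing $a$ correspond to the points of $C$ above $a=0$. We call the associated valuations $\nu$ of $K$, normalized by $\nu(a)=1$, the \emph{valuations over $a$}. They satisfy $\nu(b)=0$ and have the following two properties.

(i) An element of $S[a^{-1}]$ on which all of them are non-negative belongs to $S$. This holds because $S$ is normal.

(ii) For every non-zero homogeneous $c\in S[a^{-1}]$, one of them satisfies $\nu(c)\leq\wt c$. Otherwise $c/a^{\wt c}$ would be a non-zero regular function on $C$ vanishing above $a=0$.
\end{parn}

\subsection{Automorphisms of infinitesimal neighborhoods}

The first lemma is a special case of the lifting theorem of \cite{EMV}. We recall the proof, since it shows where homogeneity is lost.

\begin{lem}\label{lem:lift}
Let $\Lambda$ be a $\mathbb{Q}$-algebra and let $F,G\in\Lambda[a][f,g]$. Suppose that $(F,G)\equiv(f,g)$ modulo $a$ and that $\partial(F,G)/\partial(f,g)\equiv1$ modulo $a^{N}$. Then there is a $\Lambda[a]$-automorphism $\sigma$ of $\Lambda[a][f,g]$ with $(\sigma f,\sigma g)\equiv(F,G)$ modulo $a^{N}$.
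\end{lem}

\begin{proof}
Consider $\varphi=(F,G)$ as a polynomial map, and suppose that $\varphi\equiv(f,g)+a^{i}(F_{1},G_{1})$ modulo $a^{i+1}$, where $1\leq i<N$ and $F_{1},G_{1}\in\Lambda[f,g]$. The condition on the Jacobian gives $\partial_{f}F_{1}+\partial_{g}G_{1}=0$, so $(F_{1},G_{1})=(\partial_{g}H,-\partial_{f}H)$ for some $H\in\Lambda[f,g]$ without constant term. Since $\Lambda\supset\mathbb{Q}$, the polynomial $H$ is a sum of terms $c(f+jg)^{l}$ with $c\in\Lambda$, $j\in\mathbb{Z}$ and $l\geq1$. To such a term we attach the map
\[
(f,g)\mapsto(f,g)+a^{i}cl(f+jg)^{l-1}\cdot(j,-1).
\]
It fixes $f+jg$ and is an automorphism with Jacobian $1$. The composite $\psi$ of these maps is congruent to $\varphi$ modulo $a^{i+1}$. Thus $\psi^{-1}\circ\varphi$ has the same Jacobian as $\varphi$ and is the identity modulo $a^{i+1}$. We conclude by induction on $i$.
\end{proof}

The second lemma does respect gradings, at the cost of one more variable. As in Danielewski's construction \cite{Dan}, it exhibits one variety as a cylinder in two ways. This form of the argument goes back to Asanuma \cite{As99}.

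\begin{lem}\label{lem:exchange}
Let $\Lambda$ be a graded domain containing $R$ as a graded subring, and let $z$ be a homogeneous variable. Let $H,U_{1},U_{2}\in\Lambda[z]$ be homogeneous, with $\wt H=\wt z$ and $H\equiv z$ modulo $a$. If $N\geq1$ and $t$ is a variable of weight $\wt z-N$, then there is an isomorphism of graded $\Lambda$-algebras
\[
\Lambda\bigl[z,a^{-N}U_{1}(H),a^{-N}U_{2}(H)\bigr][t]\simeq\Lambda\bigl[z,a^{-N}U_{1}(z),a^{-N}U_{2}(z)\bigr][t].
\]
\end{lem}

\begin{proof}
The graded endomorphism $z\mapsto H$ of $(\Lambda/a^{N})[z]$ is the identity modulo a nilpotent ideal, hence is invertible. Let the homogeneous polynomial $H^{*}\in\Lambda[z]$ represent its inverse, and let $z'$ be a second variable of the same weight as $z$. In $\Lambda[z,z']$ we have an equality of ideals
\[
I=\bigl(a^{N},\,z'-H(z),\,U_{1}(H(z)),\,U_{2}(H(z))\bigr)=\bigl(a^{N},\,z-H^{*}(z'),\,U_{1}(z'),\,U_{2}(z')\bigr).
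\]
The first set of generators identifies $\Lambda[z,z'][a^{-N}I]$ with the left hand side, where $t=a^{-N}(z'-H(z))$. The second identifies it with the right hand side, written in the variable $z'$, where $t=a^{-N}(z-H^{*}(z'))$.
\end{proof}

\subsection{Lines in the affine plane}

\begin{parn}
Let $K$ be a field of characteristic zero. We say that $h\in K[f,g]$ \emph{defines a line} if $K[f,g]/(h)$ is isomorphic as a $K$-algebra to a polynomial ring $K[s]$. This is the case for every member of a system of variables of $K[f,g]$. We use the Abhyankar--Moh Theorem \cite{AM} in the following form: if two non-constant polynomials generate the algebra $K[s]$, then the degree of one of them divides the degree of the other. We let $\Omega$ be an algebraic closure of $K(g)$.
\end{parn}

\begin{lem}\label{lem:line}
Suppose that $h\in K[f,g]$ defines a line and that $D=\deg_{f}h\geq1$. Then $h=c\prod_{i=1}^{D}(f-\rho_{i})$ with $c\in K^{*}$ and $\rho_{i}\in\Omega$. Moreover, for all $d_{1},d_{2}\in K$, the polynomial
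\[
\Psi=\prod_{i<j}\bigl(\omega-d_{1}(\rho_{i}-\rho_{j})^{2}-d_{2}g\bigr)
\]
belongs to $K[g][\omega]$ and satisfies $\deg_{g}\Psi\leq D(D-1)/2$.
\end{lem}

\begin{proof}
Let $\varphi,\psi\in K[s]$ be the images of $f$ and $g$. Since $h\notin K[g]$, the polynomial $\psi$ is not constant. Let $s_{i}\in\Omega$ be the roots of $\psi(s)=g$, and put $\rho_{i}=\varphi(s_{i})$. As $\varphi$ generates $K(s)$ over $K(\psi)$, the monic polynomial $\prod_{i}(f-\rho_{i})\in K[g][f]$ is irreducible. It lies in the ideal $(h)$, so it equals $h$ up to a factor in $K^{*}$. In particular $\deg\psi=D$. The coefficients of $\Psi$ are symmetric in the $\rho_{i}$, so they belong to $K[g]$.

For the bound on the degree we may assume that $D\geq2$. Write $\varphi=Q(\psi)+\varphi_{1}$, where $Q$ is a polynomial over $K$ and $\varphi_{1}$ has minimal degree. Then $K[\varphi_{1},\psi]=K[s]$, so $\varphi_{1}$ is not constant, and $D$ does not divide $\deg\varphi_{1}$ by minimality. By the Abhyankar--Moh Theorem, $\deg\varphi_{1}$ is a proper divisor of $D$, whence $\deg\varphi_{1}\leq D/2$. Extend the valuation $-\deg_{g}$ of $K(g)$ to $\Omega$. Then $\deg_{g}s_{i}=1/D$, and $\rho_{i}-\rho_{j}=\varphi_{1}(s_{i})-\varphi_{1}(s_{j})$ has degree at most $1/2$. So each of the $D(D-1)/2$ roots of $\Psi$ has degree at most $1$.
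\end{proof}

\section{Graded polynomial rings without homogeneous variables}

\subsection{Twisting the Nagata automorphism}

\begin{parn}\label{par:nagata}
We fix an integer $r\geq30$ and we put
\[
m=3r-1,\qquad\alpha=a^{m},\qquad\beta=b^{4r-1}.
\]
We grade $P=R[f,g]$ by $\wt f=2r-1$ and $\wt g=-1$, so that $q=f^{2}+\beta g$ is homogeneous. Consider the elements
\begin{equation}\label{eq:wxy}
w=\frac{q}{\alpha^{2}},\qquad x=\frac{f-\beta w}{\alpha},\qquad y=\frac{w-x^{2}}{\beta}=\frac{g+2fw-\beta w^{2}}{\alpha^{2}}
\end{equation}
of $P[a^{-1}]$. They are homogeneous, with $\wt x=-r$ and $\wt y=1-6r$. We have $x=\alpha^{-3}\xi(f,g)$ and $y=\alpha^{-6}\eta(f,g)$, where
\[
\xi=\alpha^{2}f-\beta q\quad\text{and}\quad\eta=\alpha^{4}g+2\alpha^{2}fq-\beta q^{2}
\]
belong to $P$. Conversely $w=\beta y+x^{2}$, $f=\alpha x+\beta w$ and $g=\alpha^{2}y-2fw+\beta w^{2}$. Thus $P[x,y]=R[x,y]$ is a polynomial ring over $R$ in two homogeneous variables.
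\end{parn}

\begin{parn}\label{par:Ap}
Let $p\in k[T]$ satisfy $p(0)=1$, and let $\theta\in k[T]$ be the inverse of the derivative $(Tp)'$ modulo $T^{6m}$, taken of degree less than $6m$. Since $ag$ has weight zero, the polynomials
\[
F=f\,\theta(ag)\quad\text{and}\quad G=g\,p(ag)
\]
are homogeneous, of the same weights as $f$ and $g$. We define a graded subalgebra of $P[a^{-1}]$ by
\[
A_{p}=P[X,Y],\qquad X=\alpha^{-3}\xi(F,G),\qquad Y=\alpha^{-6}\eta(F,G).
\]
For the constant polynomial $p=1$ we recover $A_{1}=R[x,y]$.
\end{parn}

\begin{prop}\label{prop:poly}
For every $p$ as above the following hold:

1) $A_{p}$ is a polynomial ring in two variables over $R$.

2) If $t$ is a variable of weight $-1-6m=5-18r$, then $A_{p}[t]$ and $R[x,y,t]$ are isomorphic as graded $R$-algebras.
\end{prop}

\begin{proof}
The pair $(F,G)$ is congruent to $(f,g)$ modulo $a$, and its Jacobian $\theta(ag)\cdot(Tp)'(ag)$ is congruent to $1$ modulo $a^{6m}=\alpha^{6}$. By Lemma \ref{lem:lift} there is an $R$-automorphism $\sigma$ of $P$ with $(\sigma f,\sigma g)\equiv(F,G)$ modulo $\alpha^{6}$. Extend it to $P[a^{-1}]$. Then $X-\sigma x$ and $Y-\sigma y$ belong to $P$, and so
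\[
A_{p}=P[\sigma x,\sigma y]=\sigma(P[x,y])=R[\sigma x,\sigma y].
\]

For the second assertion we use Lemma \ref{lem:exchange} twice. First take $\Lambda=R[g]$, $z=f$, $H=F$ and $N=6m+2r$, with $U_{1}=a^{N-3m}\xi(z,G)$ and $U_{2}=a^{N-6m}\eta(z,G)$. Then take $\Lambda=R[f]$, $z=g$, $H=G$ and $N=6m$, with $U_{1}=\alpha^{3}\xi(f,z)$ and $U_{2}=\eta(f,z)$. In both cases $\wt z-N=-1-6m$, and we obtain
\[
A_{p}[t]\simeq P\bigl[\alpha^{-3}\xi(f,G),\alpha^{-6}\eta(f,G)\bigr][t]\simeq P[x,y][t].\qedhere
\]
\end{proof}

\subsection{Lines of negative weight}

\begin{parn}\label{par:roots}
Let $S$ and $K$ be as in \ref{par:S}. We identify $A_{p,S}=S\otimes_{R}A_{p}$ with the subalgebra $S[f,g,X,Y]$ of $S[a^{-1}][f,g]$. Let $\nu$ be a valuation over $a$. We extend it to $K(g)$ by $\nu(\sum c_{i}g^{i})=\min\nu(c_{i})$, and then in any way to the algebraic closure $\Omega$. As a polynomial in $f$,
\[
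\alpha^{3}X=\alpha^{2}F-\beta F^{2}-\beta^{2}G=-\beta\,\theta(ag)^{2}(f-\rho_{+})(f-\rho_{-})
\]
has coefficients of non-negative valuation, the leading one being of valuation zero. Hence its roots $\rho_{\pm}\in\Omega$ have non-negative valuation. We have
\begin{equation}\label{eq:disc}
(\rho_{+}-\rho_{-})^{2}=\frac{\alpha^{4}\beta^{-2}-4\beta G}{\theta(ag)^{2}}=-4\beta g\,\Delta_{p}(ag)+\varepsilon,\qquad\nu(\varepsilon)\geq4m,
\end{equation}
where $\Delta_{p}=p\cdot((Tp)')^{2}\in k[T]$. In particular $\nu(\rho_{+}-\rho_{-})=0$.

If $p=1+\sum_{i\geq1}p_{i}T^{i}$, the coefficient of $T^{i}$ in $\Delta_{p}$ is $(2i+3)p_{i}$ plus a polynomial without constant term in $p_{1},\ldots,p_{i-1}$. So $p$ and $\Delta_{p}$ determine each other modulo every power of $T$.
\end{parn}

\begin{lem}\label{lem:eval}
Let $z\in\Omega$ satisfy $\nu(z-\rho_{+})\geq3m$ or $\nu(z-\rho_{-})\geq3m$. Then $\nu(h(z,g))\geq0$ for every $h\in A_{p,S}$.
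\end{lem}

\begin{proof}
It suffices to check this on generators. It is clear for $f$, $g$ and the elements of $S$, and it holds for $X$ by the factorization in \ref{par:roots}. By \eqref{eq:wxy} we have $Y=\beta^{-2}(F-\alpha X)-\beta^{-1}X^{2}$, and $\nu(\beta)=0$. So it holds for $Y$ as well.
\end{proof}

We call $p$ \emph{admissible} if $p\equiv1+T^{24}$ modulo $T^{25}$. In this case $\Delta_{p}\equiv1+51\,T^{24}$ modulo $T^{25}$. The next result is the main step of the paper.

\begin{prop}\label{prop:key}
Let $p$ be admissible, and let $h\in A_{p,S}$ be a homogeneous element of negative weight which defines a line in $K[f,g]$. Then $h\in K[g]$.
\end{prop}

\begin{proof}
Suppose that $D=\deg_{f}h\geq1$, and write $h=c\prod_{i=1}^{D}(f-\rho_{i})$ as in Lemma \ref{lem:line}. The coefficient $c$ is a non-zero homogeneous element of $S[a^{-1}]$ of weight $\wt h-(2r-1)D$. By \ref{par:val}(ii) we can choose a valuation $\nu$ over $a$ such that
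\begin{equation}\label{eq:lead}
-\nu(c)>(2r-1)D.
\end{equation}
Extend it to $\Omega$ as in \ref{par:roots}. Let $I_{\pm}$ be the set of indices $i$ with $\nu(\rho_{i}-\rho_{\pm})>24$, and let $M_{\pm}$ be its cardinality. The sets $I_{+}$ and $I_{-}$ are disjoint because $\nu(\rho_{+}-\rho_{-})=0$.

We first bound $M_{\pm}$ from below. Put $z=\rho_{\pm}+\mu a^{3m}$ with $\mu\in k$. For all but finitely many $\mu$ we have $\nu(z-\rho_{i})=\min\{\nu(\rho_{\pm}-\rho_{i}),3m\}$ for every $i$. Lemma \ref{lem:eval} then gives
\[
-\nu(c)\leq\sum_{i=1}^{D}\min\{\nu(\rho_{\pm}-\rho_{i}),3m\}\leq3mM_{\pm}+24(D-M_{\pm}).
\]
Combining this with \eqref{eq:lead}, and using $3m=9r-3$ and $r\geq30$, we find
\begin{equation}\label{eq:lower}
M_{\pm}>\frac{2r-25}{9r-27}\,D\geq\frac{D}{7}.
\end{equation}

Next we bound $M_{+}M_{-}$ from above. Put
\[
\omega_{ij}=a^{-24}\bigl((\rho_{i}-\rho_{j})^{2}+4\beta g\bigr)\quad\text{and}\quad\Psi=\prod_{i<j}(\omega-\omega_{ij}).
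\]
By Lemma \ref{lem:line}, $\Psi\in K[g][\omega]$ and $\deg_{g}\Psi<D^{2}/2$. Choose $d\in K^{*}$ such that the coefficients of $d\Psi$ have minimal valuation zero. If $K_{\nu}$ denotes the residue field of $K$, the reduction $\overline{d\Psi}$ is a non-zero element of $K_{\nu}[g][\omega]$, of degree less than $D^{2}/2$ in $g$.

For $i\in I_{+}$ and $j\in I_{-}$, the elements $\rho_{i}-\rho_{j}$ and $\rho_{+}-\rho_{-}$ have valuation zero and their difference has valuation greater than $24$. So by \eqref{eq:disc}, $\omega_{ij}$ belongs to the valuation ring of $\Omega$ and has residue $-204\,\overline{\beta}g^{25}$, where $\overline{\beta}\in K_{\nu}^{*}$. The product of these $M_{+}M_{-}$ monic factors $\omega-\omega_{ij}$ divides $d\Psi$ over the valuation ring. Hence the monic polynomial $(\omega+204\,\overline{\beta}g^{25})^{M_{+}M_{-}}$ divides $\overline{d\Psi}$, and the quotient lies in $K_{\nu}[g][\omega]$. Comparing degrees in $g$ we obtain
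\[
25\,M_{+}M_{-}<D^{2}/2.
\]
But \eqref{eq:lower} gives $25\,M_{+}M_{-}>25D^{2}/49>D^{2}/2$, a contradiction.
\end{proof}

\subsection{Graded isomorphisms}

We say that an isomorphism of graded $k$-algebras $\Phi:A_{\tilde{p},S}\rightarrow A_{p,S}$ \emph{respects the base} if $\Phi(S)=S$, $\Phi(a)\in k^{*}a$ and $\Phi(b)\in k^{*}b$. This includes all isomorphisms of graded $S$-algebras.

\begin{thm}\label{thm:graded}
Let $p$ and $\tilde{p}$ be admissible.

1) There is no graded isomorphism $A_{1,S}\rightarrow A_{p,S}$ which respects the base.

2) If there is a graded isomorphism $A_{\tilde{p},S}\rightarrow A_{p,S}$ which respects the base, then $\tilde{p}(\kappa T)\equiv p(T)$ modulo $T^{3m}$ for some $\kappa\in k^{*}$.
\end{thm}

\begin{proof}
An isomorphism $\Phi$ which respects the base extends to an automorphism of $K[f,g]$ preserving $K$, and so takes systems of variables over $K$ to systems of variables over $K$. In the first case, $\Phi(x)$ and $\Phi(y)$ would be homogeneous of negative weights and would generate $K[f,g]$. This is impossible by Proposition \ref{prop:key}.

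In the second case, the same proposition shows that the variable $\Phi(g)$ belongs to $K[g]$. It follows that
\[
\Phi(g)=c_{1}g+c_{0}\quad\text{and}\quad\Phi(f)=c_{2}f+Q(g),
\]
where $Q\in K[g]$ and where $c_{0},c_{1},c_{2}\in S[a^{-1}]$ are homogeneous of weights $-1$, $0$, $0$, with $c_{1}c_{2}\neq0$. Let $\nu$ be any valuation over $a$. Applying Lemma \ref{lem:eval} to $\Phi(g)$ and $\Phi(f)$ with $z=\rho_{\pm}$, we get $\nu(c_{1}g+c_{0})\geq0$ and $\nu(c_{2})=\nu(c_{2}(\rho_{+}-\rho_{-}))\geq0$. So the $c_{i}$ belong to $S$ by \ref{par:val}(i). Hence $c_{0}=0$ and $c_{1},c_{2}\in k^{*}$. In particular $\Phi(ag)=\kappa ag$ for some $\kappa\in k^{*}$.

Now fix $\nu$. Let $\tilde{X}\in A_{\tilde{p},S}$ be the element defined as in \ref{par:Ap}, and consider $h=\Phi(\alpha^{3}\tilde{X})$. This is a quadratic polynomial in $f$ whose leading coefficient has valuation zero. By \eqref{eq:disc} for $\tilde{p}$, its roots $\tau_{1},\tau_{2}\in\Omega$ satisfy
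\[
(\tau_{1}-\tau_{2})^{2}=-4\kappa'\beta g\,\Delta_{\tilde{p}}(\kappa ag)+\varepsilon',\qquad\nu(\varepsilon')\geq4m,
\]
for some $\kappa'\in k^{*}$. Thus $\nu(\tau_{1}-\tau_{2})=0$. Since $h\in\alpha^{3}A_{p,S}$, Lemma \ref{lem:eval} gives
\[
\nu(\rho_{\pm}-\tau_{1})+\nu(\rho_{\pm}-\tau_{2})\geq3m.
\]
One of the two terms is at most $\nu(\tau_{1}-\tau_{2})=0$, so the other one is at least $3m$. As $\nu(\rho_{+}-\rho_{-})=0$, we may number the roots so that $\nu(\rho_{+}-\tau_{1})\geq3m$ and $\nu(\rho_{-}-\tau_{2})\geq3m$. Then $(\tau_{1}-\tau_{2})^{2}-(\rho_{+}-\rho_{-})^{2}$ has valuation at least $3m$, that is,
\[
\kappa'\Delta_{\tilde{p}}(\kappa T)\equiv\Delta_{p}(T)\pmod{T^{3m}}.
\]
The constant terms give $\kappa'=1$. Since $\Delta_{\tilde{p}}(\kappa T)$ is the polynomial $\Delta$ attached to $\tilde{p}(\kappa T)$, the last remark of \ref{par:roots} completes the proof.
\end{proof}

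\section{Isomorphy types of bundles and of $\Gm$-actions}

We keep the integers $r\geq30$ and $m=3r-1$. For $\lambda=(\lambda_{26},\ldots,\lambda_{3m-1})\in k^{9r-29}$ we consider the admissible polynomial
\[
p_{\lambda}=1+T^{24}+T^{25}+\sum_{i=26}^{3m-1}\lambda_{i}T^{i}.
\]
A congruence $p_{\mu}(\kappa T)\equiv p_{\lambda}(T)$ modulo $T^{3m}$ forces $\kappa^{24}=\kappa^{25}=1$, hence $\kappa=1$ and $\mu=\lambda$. Since $r$ can be taken arbitrarily large, the two theorems below contain the statements of the introduction, the case of affine curves having been recalled there.

\subsection{Bundles of affine planes over projective curves}

\begin{thm}\label{thm:bundles}
Let $C$ be a smooth connected projective curve and let $\gamma:C\rightarrow\PP^{1}$ be a finite morphism. Let $E$ and $L$ be the total spaces of $\gamma^{*}(\OO_{\PP^{1}}(-r)\oplus\OO_{\PP^{1}}(1-6r))$ and $\gamma^{*}\OO_{\PP^{1}}(5-18r)$, and let $V_{\lambda}=\gamma^{*}V(A_{p_{\lambda}})$. Then:

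1) $V_{\lambda}$ is a Zariski locally trivial $\A^{2}$-bundle, and $V_{\lambda}\times_{C}L\simeq E\oplus L$ as schemes over $C$.

2) $V_{\lambda}$ is not isomorphic over $C$ to a vector bundle.

3) $V_{\lambda}$ and $V_{\mu}$ are isomorphic over $C$ only if $\lambda=\mu$.
\end{thm}

\begin{proof}
The first assertion follows from \ref{par:VA} and Proposition \ref{prop:poly}. The third one follows from \ref{par:S} and Theorem \ref{thm:graded}(2).

Suppose that $V_{\lambda}$ is isomorphic over $C$ to a vector bundle $E'$. Then $E'\oplus L$ and $E\oplus L$ are isomorphic as schemes over $C$. The relative tangent bundle of a vector bundle restricts along every section to the bundle itself, so they are isomorphic as vector bundles. By the Krull--Schmidt theorem for vector bundles on a projective variety \cite{Ati}, we get $E'\simeq E=\gamma^{*}V(A_{1})$. By \ref{par:S} the graded $S$-algebras $A_{1,S}$ and $A_{p_{\lambda},S}$ are then isomorphic, which contradicts Theorem \ref{thm:graded}(1).
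\end{proof}

If $C$ has positive genus, every morphism $\A^{2}\rightarrow C$ is constant, and so an isomorphism between the total spaces of two $\A^{2}$-bundles over $C$ covers an automorphism of $C$. In this case $V_{\lambda}$ is not even isomorphic as an abstract variety to the total space of a vector bundle on $C$.

\subsection{Actions of the multiplicative group on $\A^{4}$}

\begin{parn}\label{par:B}
The grading of $A_{p}$ defines a $\Gm$-action on $\A^{4}$, but a conjugation between two such actions has no reason to respect the base. We remedy this by passing to a cover in which the divisors $a=0$ and $b=0$ are fixed loci of finite subgroups. Embed $R$ in $k[u,v]$ by $a=u^{3}$ and $b=v^{2}$, and let
\[
B_{p}=k[u,v]\otimes_{R}A_{p}=\bigoplus_{0\leq i\leq2,\;0\leq j\leq1}u^{i}v^{j}A_{p}.
\]
We grade $B_{p}$ by multiplying all weights in $A_{p}$ by $6$ and by putting $\wt u=2$ and $\wt v=3$. By Proposition \ref{prop:poly}, $B_{p}$ is a polynomial ring in four variables over $k$. Its grading is thus a faithful $\Gm$-action on $\A^{4}$, and two such actions are conjugate if and only if the graded $k$-algebras are isomorphic. The action on $\Spec(B_{1})=\Spec(k[u,v,x,y])$ is linear, with weights $(2,3,-6r,6-36r)$.
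\end{parn}

\begin{thm}\label{thm:actions}
The $\Gm$-actions on $\Spec(B_{p_{\lambda}})\simeq\A^{4}$ form an algebraic family parametrized by $\lambda\in\A^{9r-29}$. They are non-linearizable and pairwise non-conjugate. Each has a unique fixed point, and its product with the line of weight $30-108r$ is conjugate to the linear action on $\A^{5}$ with weights $(2,3,-6r,6-36r,30-108r)$.
\end{thm}

\begin{proof}
By Proposition \ref{prop:poly}(2), there is a graded isomorphism $B_{p}[t]\simeq B_{1}[t]$, where $\wt t=30-108r$. This gives the last assertion. It also shows that $\Spec(B_{p})$ has a unique fixed point, with the same tangent representation as $\Spec(B_{1})$. So if the action on $\Spec(B_{p})$ is linearizable, then $B_{p}\simeq B_{1}$ as graded algebras.

Let $\Phi:B_{\tilde{p}}\rightarrow B_{p}$ be any graded isomorphism. The decomposition in \ref{par:B} shows that the homogeneous elements of weight prime to $3$ generate the ideal $(u)$, that those of odd weight generate $(v)$, and that those of weight divisible by $6$ span $A_{p}$. The same holds in $B_{\tilde{p}}$. Since the units of $B_{p}$ are constant, $\Phi(u)\in k^{*}u$ and $\Phi(v)\in k^{*}v$. Therefore $\Phi$ restricts to a graded isomorphism $A_{\tilde{p}}\rightarrow A_{p}$ which respects the base. By Theorem \ref{thm:graded} with $S=R$, our actions are non-linearizable and pairwise non-conjugate.

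Finally, treat the $\lambda_{i}$ as variables of weight zero. The coefficients of $\theta$ are polynomials in $\lambda$, so the constructions of \ref{par:Ap} and \ref{par:B} define a graded $k[\lambda]$-algebra $\mathcal{B}$. The proof of Proposition \ref{prop:poly}(1), with Lemma \ref{lem:lift} applied to $\Lambda=k[\lambda,b]$, gives $\mathcal{B}=k[\lambda][u,v,\sigma x,\sigma y]$. The grading of $\mathcal{B}$ is thus a $\Gm$-action on $\A^{9r-29}\times\A^{4}$ over $\A^{9r-29}$. The fiber of $\mathcal{B}$ at a point $\lambda$ has a graded surjection onto $B_{p_{\lambda}}$. Both rings are domains of dimension four, so this surjection is an isomorphism.
\end{proof}

\begin{example}
For $r=30$ we have $\alpha=a^{89}$ and $\beta=b^{119}$. We obtain a family with $241$ parameters of $\A^{2}$-bundles over $\PP^{1}$ whose fiber products with $\OO_{\PP^{1}}(-535)$ are all isomorphic to $\OO_{\PP^{1}}(-30)\oplus\OO_{\PP^{1}}(-179)\oplus\OO_{\PP^{1}}(-535)$, and a family with $241$ parameters of $\Gm$-actions on $\A^{4}$ with weights $(2,3,-180,-1074)$ at the fixed point. Both families are defined over $\mathbb{Q}$. Hence they exist over every field of characteristic zero, and their members remain distinct over its algebraic closure.

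For $n>4$, let $\Gm$ act on $\A^{n}=\Spec(B_{p_{\lambda}})\times\A^{n-4}$ by $s\cdot(z,z')=(s^{2}\cdot z,sz')$. The fixed locus of $-1$ is $\Spec(B_{p_{\lambda}})\times\{0\}$, on which $\Gm/\{\pm1\}$ acts as before. So these actions are again pairwise non-conjugate and non-linearizable, although they are stably linearizable and have a single fixed point.
\end{example}

\end{document}
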